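\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title[A uniform Waldhausen conjecture]{Heegaard surfaces and product regions: a uniform version of the Waldhausen conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of isotopy classes of genus $g$ Heegaard splittings of a closed, orientable, irreducible and atoroidal 3--manifold is bounded by a constant that depends only on $g$, and not on the manifold.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every closed orientable 3--manifold is a union of two handlebodies glued along their boundaries. The classification of these decompositions, the Heegaard splittings, starts with the question of how many there are in a given genus. A manifold containing an incompressible torus may have infinitely many up to isotopy, see \cite{BD}. The generalized Waldhausen conjecture asserts that an irreducible atoroidal manifold has only finitely many. It was proved by Johannson \cite{Jo} for Haken manifolds and by Li \cite{L1} in general.

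This finiteness theorem has since been strengthened in several ways. Li showed that a non-Haken manifold has finitely many irreducible splittings altogether \cite{L2}, and gave an algorithm that lists the splittings of a given genus \cite{L3}. For non-Haken hyperbolic manifolds, Colding and Gabai \cite{CoG} found a computable bound on the number of irreducible splittings, and Colding, Gabai and Ketover \cite{CGK} showed how to list them without repetition. In all of these results, the bound on the number of splittings depends on the manifold. The purpose of this paper is to remove that dependence.

\begin{theorem}\label{main}
For every $g$ there is a number $N(g)$ such that every closed, orientable, irreducible and atoroidal 3--manifold has at most $N(g)$ Heegaard splittings of genus $g$, up to isotopy.
\end{theorem}

There is no hypothesis on the volume or the injectivity radius, the manifold may be Haken, and the splittings may be weakly reducible. We do not obtain an explicit formula for $N(g)$.

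We briefly outline the proof. By geometrization, the main case is that of a hyperbolic manifold $M$. Using minimal surfaces and mean curvature flow, we show that all but a bounded part of $M$ is covered by boundedly many products, each sliced by surfaces of bounded size (section~\ref{Sstack}). Such a product may be short in one part of the surface and very long in another, because the slices can pass through Margulis tubes. We therefore subdivide it recursively, until what remains consists of boundedly many simplices, tubes, and long products over subsurfaces (section~\ref{Sblock}). A strongly irreducible surface can be isotoped so that it has bounded area, avoids the ends of the long products, and is compressible in each of these regions either on both sides or on neither. It then meets each region in one of boundedly many ways, whatever the gluing maps and filling slopes may be (sections~\ref{Slocal} and \ref{Scount}). This proves the following theorem, from which Theorem~\ref{main} is deduced in section~\ref{Sproof}. Strongly irreducible surfaces are defined in section~\ref{SScurves}.

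\begin{theorem}\label{T2}
For every $g$ there is a number $N'(g)$ with the following property. Let $M$ be a closed orientable hyperbolic 3--manifold of Heegaard genus at most $g$. Then $M$ contains at most $N'(g)$ isotopy classes of closed connected orientable surfaces of genus at most $g$ that are incompressible or strongly irreducible.
\end{theorem}

For incompressible surfaces, Eudave-Mu\~noz and Shor \cite{ES} obtained a bound of this kind for families of \emph{disjoint} non-parallel surfaces. Lackenby and Tsvietkova \cite{LT} bounded the number of all isotopy classes of a given genus by a polynomial in the volume, with no assumption on the Heegaard genus.

Several ideas in the proof come from earlier work. The use of minimal surfaces to describe manifolds of bounded Heegaard genus is discussed by Souto \cite{So}, and Biringer and Souto \cite{BS} found decompositions into blocks and product regions under a lower bound on the injectivity radius. The iteration of min-max in section~\ref{Sstack} follows the scheme of Pitts and Rubinstein, completed in \cite{KLS}. The recursion in section~\ref{Sblock} is suggested by the hierarchies of Masur and Minsky \cite{MM}, although we do not use the curve complex. Our sweepout arguments are of the kind used in \cite{RS,BSS}; in particular, Lemma~\ref{Lposition} refines the thick isotopy argument of \cite{CGK}. Lemma~\ref{Lsolid} is a variant of a theorem of Scharlemann \cite{S}.

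\section{Heegaard splittings, compressing curves and tubes}\label{Spre}

\begin{notation}
We fix $g\ge2$. Until section~\ref{Sproof}, $M$ is a closed orientable hyperbolic 3--manifold of Heegaard genus at most $g$. A quantity is \emph{bounded} if it has an upper bound depending only on $g$. Surfaces are embedded, and they are orientable unless they are called one-sided. Curves on surfaces are simple and closed. A closed incompressible surface has no sphere components, so in $M$ its components have genus at least 2. We write $int(X)$ for the interior of $X$.
\end{notation}

\subsection{Heegaard splittings}

A \emph{compression body} $V$ is obtained from $\partial_+V\times I$, with $\partial_+V$ closed and connected, by attaching 2--handles to one end and capping the resulting spheres with balls. We put $\partial_-V=\partial V-\partial_+V$, and call $V$ \emph{trivial} if it is a product. A \emph{Heegaard splitting} $X=V\cup_HW$ of a compact 3--manifold is a decomposition into compression bodies with $\partial_+V=\partial_+W=H$. It is \emph{weakly incompressible} if every compressing disk for $H$ in $V$ meets every compressing disk for $H$ in $W$. It is \emph{strongly irreducible} if, in addition, $V$ and $W$ are both non-trivial.

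By Haken's lemma and \cite{CG}, a manifold with a weakly incompressible splitting of genus at least 2 is irreducible, and a manifold with a strongly irreducible splitting has incompressible boundary. By \cite{ST1}, a strongly irreducible splitting of $F\times I$, where $F$ is closed of genus at least 2, consists of two horizontal copies of $F$ joined by a vertical tube.

Put $c(X,H)=\chi(\partial X)-2\chi(H)$. If $H$ and the components of $\partial X$ have genus at least 2, then $c(X,H)\ge0$, with equality only if $V$ and $W$ are both trivial.

\begin{theorem}[\cite{ST2}; see section 3 of \cite{La}]\label{Tthin}
Every irreducible Heegaard splitting of $M$ of genus $k$ is the amalgamation of a generalized splitting of the following kind. There is a closed incompressible surface $F$, possibly empty, and each component $X_i$ of $M$ cut along $F$ has a strongly irreducible splitting $V_i\cup_{H_i}W_i$ of genus at most $k$. Moreover $\sum c(X_i,H_i)=4k-4$. The amalgamation is determined up to isotopy by $F$, these splittings, and the order in which they are arranged.
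\end{theorem}

Here we have omitted the product components with trivial splittings, which do not affect the amalgamation. If $k\le g$, the number of $X_i$ and the number and genera of the components of $F$ are bounded.

\subsection{Compressing curves}\label{SScurves}

A closed connected surface $H\subset M$ is \emph{strongly irreducible} if it is a strongly irreducible Heegaard surface for a compact submanifold $X=V\cup_HW$ whose boundary is empty or incompressible in $M$. A \emph{$V$--curve} is an essential curve on $H$ that bounds a disk in $V$, and a \emph{$W$--curve} is defined in the same way. Both are called \emph{compressing curves}. We carry these notions along under isotopies of $H$. An incompressible surface has no compressing curves.

\begin{lemma}\label{Lbasic}
Let $H\subset M$ be connected, and incompressible or strongly irreducible.
\begin{enumerate}
\item Every $V$--curve meets every $W$--curve.
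\item If a curve on $H$ bounds an embedded disk that is transverse to $H$ along its boundary, then it is inessential or it is a compressing curve.
\item The complement in $H$ of finitely many disjoint disks does not lie in a ball or a solid torus.
\item No ball contains both a $V$--curve and a $W$--curve.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $H$ is strongly irreducible. Part 1 is the definition. For part 2, surger the disk off the incompressible surface $\partial X$ and apply Scharlemann's no nesting lemma \cite[Lemma 2.2]{S}. Part 3 holds because $\pi_1(H)$ surjects onto $\pi_1(X)$, which is a non-abelian subgroup of $\pi_1(M)$. For part 4, enlarge the ball $B$ so that $\partial B$ is transverse to $H$ and disjoint from the two curves. By parts 1 and 2, all curves of $H\cap\partial B$ are inessential in $H$. So $H$ minus some disks lies in $B$, contrary to part 3.
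\end{proof}

\subsection{Tubes and cells}

Fix a number $\epsilon$ equal to half of a Margulis constant. By a \emph{tube} we mean a component $T$ of the $\epsilon$--thin part of $M$ whose radius is at least 20. For $0\le j\le9$, let $T_j\subset T$ be the concentric solid torus whose boundary is at distance $9-j$ from $\partial T$. Thus $T_0\subset\dots\subset T_9=T$. Let $M_0$ be the complement in $M$ of the sets $int(T_0)$.

The injectivity radius of $M$ has a universal positive lower bound on the 5--neighborhood of $M_0$. Fix a universal $\delta<1/100$ such that this bound exceeds $100\delta$. The flat tori $\partial T_j$ have uniformly bounded geometry. Hence $M_0$ has a smooth triangulation $\mathcal T$ in which these tori are subcomplexes, and the simplices have diameter less than $\delta/100$ and are uniformly bilipschitz to a standard simplex. To obtain it, triangulate the complement of the tubes as in \cite{Bow} (compare \cite{Br}), and extend over the layers $T_9-int(T_0)$ by subdividing prisms. A \emph{simplex} will mean a closed 3--simplex of $\mathcal T$, and a \emph{cell} is a simplex or a tube. A subset of $M_0$ of bounded diameter, in the path metric of $M_0$, meets boundedly many cells.

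\begin{lemma}\label{Lweight}
There is a bounded $w$ with the following property. Any closed surface of area at most $4\pi(g-1)+3$ can be made transverse to $\mathcal T$, with at most $w$ points on the 1--skeleton, by an ambient isotopy that moves points less than $\delta/10$.
\end{lemma}
\begin{proof}
Cover $M_0$ by small coordinate balls of a fixed size whose doubles fall into a universally bounded number of disjoint families. In each double take a cut-off translation, by a vector chosen uniformly at random from a much smaller ball, and compose these maps one family at a time. The composition has bounded derivative. Fix an edge, and fix all the vectors except that of a ball containing the edge well inside it. Crofton's formula then bounds the expected number of points of the moved surface on this edge by a constant times the area of the surface near the edge. Summing over the edges, the expected total is bounded. Transversality holds almost surely.
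\end{proof}

\section{Minimal surfaces and stacks}\label{Sstack}

A \emph{stack} is a submanifold $G=F\times[0,m]$ of $M$, where $F$ is a closed connected surface with genus between 2 and $g$. Its \emph{levels} are the surfaces $F\times\{k\}$ and its \emph{gaps} are the sets $F\times[k-1,k]$, for integers $k$. The goal of this section is the following proposition.

\begin{proposition}\label{Pstack}
There is a bounded $s$ such that $M$ contains at most $s$ disjoint stacks with the following properties.
\begin{enumerate}
\item Every gap meets at most $s$ cells.
\item At most $s$ cells meet the closure of the complement of the stacks.
\end{enumerate}
\end{proposition}

The cells in part 2 will be called \emph{exceptional}. After a small perturbation, we always assume that the levels are transverse to the tori $\partial T_j$.

In this section we replace the hyperbolic metric by a bumpy metric that is very close to it in the smooth topology \cite{Wh}. So no closed immersed minimal surface has a non-zero Jacobi field. A one-sided minimal surface is called stable if its double cover is stable. By the Gauss--Bonnet theorem, every closed minimal surface has negative Euler characteristic, and one of genus at most $g$ has area at most $A=8\pi(g-1)$.

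A \emph{piece} is a component $X$ of the manifold obtained by cutting $M$ along a closed stable minimal surface, possibly empty or disconnected, together with a weakly incompressible splitting $X=V\cup_HW$ of genus between 2 and $g$. By attaching handlebodies to $\partial X$ and extending the metric generically, we may regard $X$ as a subset of a closed manifold. We use two results from geometric analysis.

\begin{theorem}[Local min-max; Theorem 10 of \cite{KLS}, with \cite{Ke}]\label{Tminmax}
Let $X$ be a compact connected orientable 3--manifold with a bumpy metric, whose boundary is empty or is a strictly stable minimal surface. Let $H$ be a weakly incompressible Heegaard surface of $X$, of genus at least 2. Then $int(X)$ contains a closed connected minimal surface $\Sigma$ with the following property. Either $\Sigma$ or, if $\Sigma$ is one-sided, the boundary of its regular neighborhood is isotopic to a component of a surface obtained from $H$ by successive surgeries along disks.
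\end{theorem}

\begin{theorem}[Mean curvature flow with surgery; \cite{BH,HKl,HKe}]\label{Tflow}
Let $\Omega_0$ be a compact domain in a closed Riemannian 3--manifold, whose boundary has positive mean curvature. There is a decreasing family of domains $\Omega_t$, $t\ge0$, whose boundaries move by mean curvature flow except at finitely many times. At these times, necks of $\Omega_t$ are replaced by pairs of caps, and some components of high curvature, which are balls or solid tori, are discarded. The necks and discarded components may be taken as thin as we like. Either $\Omega_t$ is eventually empty, or $\partial\Omega_t$ converges smoothly, with one or two sheets, to a stable minimal surface.
\end{theorem}

Cutting a neck of radius $r$ lowers the area by a definite multiple of $r^2$ and the volume by $O(r^3)$. So we may assume that it lowers the area by more than the volume. We also note that the volume of a ball or solid torus in $M$ is at most the area of its boundary. Indeed, it lifts to $\mathbb H^3$ or to a cyclic quotient of $\mathbb H^3$, where the gradient of the distance to a point or to the axis has divergence at least 2.

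A connected surface of genus at least 2 in a piece is \emph{standard} if it is isotopic to $H$, or to a component of a surface obtained by compressing $H$ into $V$ only or into $W$ only. A one-sided surface is standard if the boundary of its regular neighborhood is standard.

\begin{lemma}\label{Lstandard}
Let $\Sigma$ be a two-sided standard surface in a piece $X$.
\begin{enumerate}
\item $\Sigma$ cuts $X$ into a compression body $V'$ with $\partial_+V'=\Sigma$, and a manifold $X'$ in which $H$ is a weakly incompressible Heegaard surface. If $V'$ is given the splitting parallel to $\Sigma$, the values of $c$ for $V'$ and $X'$ add up to $c(X,H)$.
\item Either $\Sigma$ is parallel to $H$, or it is incompressible in $X'$.
\item Every component of genus at least 2 of a surface obtained from $\Sigma$ by surgery along a disk is standard.
\end{enumerate}
\end{lemma}
\begin{proof}
Say $\Sigma$ is obtained by compressing into $V$. Then $\Sigma$ cuts off a compression body $V'\subset V$, and the closure $V''$ of $V-V'$ is a compression body with $\Sigma\subset\partial_-V''$. This gives part 1. If $\Sigma$ is not parallel to $H$, then $V''$ is non-trivial. In that case either $W$ is trivial and $X'\cong V''$, or the splitting of $X'$ is strongly irreducible. Either way $\Sigma$ is incompressible in $X'$, which proves part 2. Since $V'$ and $X'$ are irreducible, surgery along an inessential curve produces a sphere and a surface isotopic to $\Sigma$. By part 2, any other surgery is a compression into $V'$, unless $\Sigma$ is parallel to $H$. Part 3 follows.
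\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pstack}]
\emph{Step 1: cutting along stable surfaces.} Apply Theorem~\ref{Tthin} to a splitting of minimal genus. Keep one component of $F$ from each parallel class, and replace it by a least area representative. By \cite{FHS}, these representatives are disjoint, and each is embedded or double covers an embedded one-sided surface. They cut $M$ into manifolds that can be identified with distinct $X_i$. So $M$ is cut into pieces with $\sum c\le4g-4$.

If the interior of a piece contains a standard stable minimal surface, cut along it. By Lemma~\ref{Lstandard} we again get pieces with $\sum c\le 4g-4$. (If the surface is one-sided, its regular neighborhood is not a compression body, so it is the manifold $X'$ of the lemma, and only $V'$ remains.) This process stops. Otherwise Schoen's curvature estimate \cite{Sc} would give a convergent sequence of distinct stable minimal surfaces of bounded area, and hence a Jacobi field. So we may assume that no piece has a standard stable minimal surface in its interior. At most $4g-4$ pieces have $c>0$. The others are products, in which all standard surfaces are horizontal.

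\emph{Step 2: sweeping out a piece.} By Theorem~\ref{Tminmax} and Lemma~\ref{Lstandard}, the interior of each piece $X$ contains a standard minimal surface $\Sigma$, which must be unstable. Let $Z$ be a component of $X$ cut along $\Sigma$. Push its unstable boundary component slightly inwards, using the first eigenfunction of the Jacobi operator, so that the mean curvature becomes positive. Attach handlebodies to the other boundary components, and apply Theorem~\ref{Tflow} to the resulting domain $\Omega_0$.

By the maximum principle, and because the necks are thin, the handlebodies remain in $\Omega_t$ and $\partial\Omega_t$ remains in $int(Z)$. By Lemma~\ref{Lstandard}, each component of $\partial\Omega_t$ is standard, or bounds a component of $\Omega_t$ that is a ball or a solid torus. So every component of the limit is standard and stable, and by Step 1 it lies in $\partial X$. Hence the volume of $\Omega_t\cap Z$ tends to zero.

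\emph{Step 3: choosing levels.} Let $h$ denote the mean curvature of $\partial\Omega_t$. Between surgeries, the area decreases at the rate $\int h^2$. Therefore each interval $[i(A+1),(i+1)(A+1))$ contains a non-surgery time $t_i$ at which $\int h^2\le1$. The volume decreases at the rate
$$\int h\le\Big(A\int h^2\Big)^{1/2}\le A^{1/2}\Big(1+\int h^2\Big),$$
and the volume lost in surgeries is at most the area lost. So the volume lost before $t_0$, or between $t_i$ and $t_{i+1}$, is bounded. We stop at a time $t_n$ when $\Omega_t\cap Z$ has volume at most 1.

Let $L_i$ be the union of the components of $\partial\Omega_{t_i}$ of genus at least 2. The other components bound balls and solid tori of total volume at most $A$. So the $L_i$ cut $Z$ into layers of bounded volume. The Euler characteristic $\chi(L_i)$ is non-decreasing, and it increases whenever a component of genus at least 2 is compressed. If $\chi(L_i)=\chi(L_{i+1})$, the layer between them is a union of products. So all but boundedly many layers of $Z$ are unions of products, and if $c(X,H)=0$ all of them are products.

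By the monotonicity formula \cite{Si}, for a closed surface $L$ and a point $x\in L\cap M_0$, the integral of $1+h^2$ over the part of $L$ within distance $\delta$ of $x$ has a universal positive lower bound. Hence each $L_i$, and each minimal surface of bounded genus, meets boundedly many simplices. A simplex that meets a layer either meets its boundary or lies inside it. Since a layer has bounded volume, it meets boundedly many simplices. A component of a layer that meets a tube $T$ either meets a simplex in $T$ or lies in $T_0$. So each component of a layer meets boundedly many cells.

\emph{Step 4: forming stacks.} The one-sided minimal surfaces that we have used are disjoint, so they are independent in $H_2(M;\mathbb Z_2)$ and there are at most $g$ of them. Replace each by the boundary of a thin neighborhood. Now $M$ is cut by closed surfaces into connected regions, each meeting boundedly many cells and having boundedly many boundary components. All but boundedly many of the regions are products. The products therefore fit end to end into boundedly many maximal chains, or into one cycle. Deleting the first and last region of each chain, or one region of the cycle, leaves the required stacks.
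\end{proof}

\section{Blocks and windows}\label{Sblock}

We return to the hyperbolic metric, and fix stacks as in Proposition~\ref{Pstack}. In this section we locate the long products over subsurfaces inside them.

\subsection{Constants}

Choose a bounded $d\ge1$ such that any curve on a torus $\partial T_j$ that meets at most $s$ simplices has diameter at most $d$ in that torus, and put $D=10d$. Call a tube \emph{small} if some $\partial T_j$ has diameter at most $D$ or has a meridian of length at most $D$. A tube of radius $r$ and core length $\ell\le\epsilon$ has meridian length $2\pi\sinh r$ and boundary area $2\pi\ell\sinh r\cosh r$. So a small tube contains boundedly many simplices.

If $T$ is not small, a set of diameter at most $d$ in the flat torus $\partial T_j$ lies in a disk or an essential annulus of diameter at most $D$. Thus a curve on $\partial T_j$ of diameter at most $d$ is of one of two kinds:
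\begin{enumerate}
\item[(i)] it bounds a disk in $\partial T_j$ of diameter at most $D$; or
\item[(ii)] it is isotopic to a shortest closed geodesic of $\partial T_j$, which has length at most $2d$ and is not a meridian.
\end{enumerate}

Choose a bounded integer $\rho$ that exceeds by at least 2 the number of simplices meeting any subset of $M_0$ of diameter at most $D$. Let $w'$ bound the number of cells that contain at least one of $w$ given points, where $w$ is as in Lemma~\ref{Lweight}. Put $R=(2w'+1)(12\rho+2)$.

\subsection{Blocks}

Fix a stack $G$, and regard its gaps as an interval of integers. The gaps met by a non-exceptional cell form an interval. The gaps met by an exceptional cell $x$ form at most two intervals, since each component of $x\cap G$ meets $\partial G$.

Let $J$ be an interval of at least two gaps. A cell is \emph{persistent} on $J$ if it meets every gap of $J$, and is \emph{transient} otherwise. At most $s$ cells are persistent. We divide $J$ into consecutive intervals, called \emph{zones}, as follows. The first zone is the longest initial segment of $J$ all of whose gaps are met by a single transient cell; if no transient cell meets the first gap, that gap is the first zone. The next zone is chosen in the same way from what remains of $J$, and so on. Then:
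\begin{itemize}
\item a non-exceptional transient cell meets at most two zones, and they are consecutive; an exceptional transient cell meets at most four;
\item each zone is a single gap, or has more persistent cells than $J$ has.
\end{itemize}

Call a simplex \emph{removed} if it is persistent, is exceptional, or lies in a small persistent tube. There are boundedly many of these. For each persistent tube $T$ that is not small and each $j\in\{0,5,7\}$, foliate $\partial T_j$ by shortest closed geodesics and delete the leaves that meet removed simplices. The components of what remains are called \emph{bands}. There are boundedly many bands. Each is an annulus or a torus, and lies in a stack. A zone is \emph{bad} if
\begin{itemize}
\item it is met by a transient cell that is exceptional, or that contains a point within distance $2D$ in $M_0$ of a removed simplex; or
\item it contains the first or the last gap met by a band in $G$.
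\end{itemize}
There are boundedly many bad zones.

\begin{definition}
A \emph{block} of $J$ is a maximal run of consecutive zones that are not bad, provided that it has more than $8R$ zones. We number its zones $1,\dots,n$. Its \emph{core} consists of the zones $4R+1,\dots,n-4R$. A cell is called persistent or transient for the block if it is so on $J$.
\end{definition}

We apply this construction first to the interval of all the gaps of $G$. We then apply it to each zone that is not in the core of a block, regarding this zone as a new interval $J$. We continue in this way, stopping at intervals that consist of a single gap, and we do this for every stack.

\begin{lemma}\label{Lblocks}
\begin{enumerate}
\item There are boundedly many blocks. If two different blocks share a gap, one of them lies in a single zone of the other.
\item There is a set $K$ of boundedly many cells such that every cell not in $K$ is transient for some block and meets its core.
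\end{enumerate}
\end{lemma}
\begin{proof}
Each interval has boundedly many blocks, and boundedly many zones outside their cores. The number of persistent cells increases at each step until we reach a single gap, so the recursion has depth at most $s+2$. This proves part 1.

Let $K$ consist of the exceptional cells and the cells that meet every gap of some interval occurring in the recursion. A cell $x\notin K$ meets a gap. Follow this gap down the recursion. Since $x\notin K$, we cannot arrive at an interval consisting of this gap alone. So the gap lies in the core of a block, for which $x$ is transient.
\end{proof}

For a block, let $G[a,b]$ be the union of the gaps in the zones $a,\dots,b$. Let $O_j[a,b]$ be the part of $G[a,b]$ that lies in transient cells and outside $int(T_j)$ for every persistent tube $T$. The following facts are immediate from the definition of bad zones and the choice of $\rho$.
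\begin{enumerate}
\item[(O1)] $O_j[a,b]$ is disjoint from the $2D$--neighborhoods of the removed simplices. Hence it is a union of components of $G[a,b]-\bigcup int(T_j)$, the union being over the persistent tubes.
\item[(O2)] A transient cell meeting zone $k$, where $1<k<n$, lies in $G[k-1,k+1]$. A connected subset of $M_0$ of diameter at most $D$ that meets $O_0[k,k]$, where $\rho<k\le n-\rho$, lies in $O_0[k-\rho+1,k+\rho-1]$.
\item[(O3)] If a block lies in zone $k$ of a second block, then the sets $O_j$ of the first lie in the set $O_j[k,k]$ of the second.
\end{enumerate}

\subsection{Windows}

\begin{lemma}\label{Lwindow}
Fix a block, a number $j\in\{0,5,7\}$, and integers $a,b$ with $6\rho<a\le4R-6\rho$ and $n-4R+6\rho<b\le n-6\rho$. There is a compact submanifold $U$, with boundedly many components, such that
$$O_j[a+3\rho,b-3\rho]\subset U\subset O_j[a-\rho,b+\rho]$$
and the following hold.
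\begin{enumerate}
\item $\partial U$ is the union of a surface in $O_j[a-\rho,a+\rho]\cup O_j[b-\rho,b+\rho]$ and of annuli, called \emph{walls}, in the tori $\partial T_j$ of the persistent tubes.
\item Each component of $U$ is homeomorphic to $Y\times I$, with $|\chi(Y)|$ bounded, in such a way that the core of each wall is isotopic in $\partial U$ to a component of $\partial Y\times\{1/2\}$. If $Y$ is closed, it has genus at least 2.
\item Only boundedly many walls meet $G[a+3\rho,b-3\rho]$. We call these walls \emph{long}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L_a$ be a level in zone $a$. Consider the curves in $O_j[a,a]$ along which $L_a$ meets the tori $\partial T_j$ of persistent tubes. These tubes are not small, by (O1), so each curve is of kind (i) or (ii). By (O2), the disk bounded by a curve of kind (i) lies in $G[a-\rho+1,a+\rho-1]$. Since $L_a$ is incompressible in $G$, such a curve is inessential in $L_a$. Surger $L_a$ along these disks, innermost first, and discard the spheres. The result is a surface $L_a'\subset G[a-\rho,a+\rho]$, isotopic to $L_a$ in $G$, for which only curves of kind (ii) remain. Construct $L_b'$ similarly. Let $G'\cong F\times I$ be the region between $L_a'$ and $L_b'$, and put $U'=G'\cap O_j[a-\rho,b+\rho]$.

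By (O1), the frontier of $U'$ in $G'$ consists of components of the surfaces $\partial T_j\cap G'$. Let $P$ be one of them. If $P$ has boundary, it is an annulus whose core is of kind (ii), and by (O1) it lies in a band. If $P$ is a whole torus, it is itself a band. This band meets the block, and its first and last gaps do not lie in the block. So the band runs through the whole block, and contains a path crossing $G'$ from $L_a'$ to $L_b'$. It follows that $P$ is not a torus. It also follows that the band contains a component of the frontier that joins $L_a'$ to $L_b'$, and whose core is homotopic in $G$ to the core of $P$.

Thus $U'$ is a union of components of $G'$ cut along disjoint annuli. The annuli are incompressible, since their cores are not meridians. By \cite[section 3]{W2}, those that join the two ends of $G'$ are vertical after an isotopy, and the others are $\partial$--parallel. Cutting along the vertical annuli gives products $Y\times I$, where $Y$ is an essential subsurface of $F$. Each of the other annuli lies in one of these products, and its core is peripheral in $Y$, because it is homotopic to the core of a vertical annulus. Cutting along it splits off a product over an annulus, and leaves a manifold that is again homeomorphic to $Y\times I$. So $U'$ satisfies parts 1 and 2.

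By (O2), a long wall contains a point at distance more than $D$ from its boundary. Hence it contains a disk of radius $\delta$ centered at distance 1 from its boundary. These disks are disjoint, and lie within bounded distance of the at most $2s$ simplices that meet $L_a\cup L_b$. This proves part 3.

Finally, let $U$ be the union of the components of $U'$ that meet $G[a+3\rho,b-3\rho]$. Such a component either has a long wall or contains all of this connected set. So there are boundedly many.
\end{proof}

We fix one such $U$ for each choice of the block and of $j,a,b$, and call it a \emph{window}. When $j=5$, each long wall $P\subset\partial T_5$ also determines a \emph{buffer}, which is the union of the radial arcs from $P$ to $\partial T_2$. A buffer is a product $Y\times I$ with $Y$ an annulus, and its \emph{walls} are $P$ and the radial projection of $P$ to $\partial T_2$. By (O2), the buffer lies in $O_2[a-2\rho,b+2\rho]$, and the rest of its boundary lies in the zones within $2\rho$ of $a$ or $b$.

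\section{Surfaces in handlebodies, products and solid tori}\label{Slocal}

Let $H$ be as in Lemma~\ref{Lbasic}. An \emph{$H$--surface} is a disjoint union of a surface isotopic to $H$, called the main component, and some spheres. A curve on an $H$--surface is called essential, a $V$--curve or a $W$--curve if it is so on the main component.

Let $U\subset M$ be a compact submanifold and let $S$ be an $H$--surface transverse to $\partial U$. By a \emph{move in $U$} we mean one of the following: an isotopy supported in $U$ that keeps $S\cap\partial U$ fixed as a set; a surgery along a disk in $int(U)$ whose boundary is inessential in $S$; or the deletion of a sphere component lying in $U$. Since $M$ is irreducible and $H$ does not lie in a ball, the result of a move is again an $H$--surface. A move in $U$ does not change the compressing curves that lie outside $U$.

\begin{definition}
We say that $U$ \emph{sees} $V$ if some $V$--curve of $S$ lies in a ball in $int(U)$, and similarly for $W$. We call $U$ \emph{neutral} if it sees both $V$ and $W$, or neither. A system of curves $P\subset\partial U$ has \emph{at most $N$ fillings} if there is a list of at most $N$ surfaces in $U$ with the following property: for every $H$, and every $H$--surface $S$ for which $S\cap\partial U=P$ and $U$ is neutral, moves in $U$ change $S\cap U$ into a surface in the list.
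\end{definition}

\begin{lemma}\label{Lhandle}
Suppose $U$ is cut into a ball by $k\ge0$ disjoint properly embedded disks, whose boundaries meet $P$ transversely in $m$ points. Then the number of fillings of $P$ is bounded in terms of $k$ and $m$.
\end{lemma}
\begin{proof}
Replace each disk by three parallel copies. These cut $U$ into balls $B_i$, any two of which are disjoint or meet in a single disk. Let $U_i$ be the intersection of $int(U)$ with a small open neighborhood of $B_i$. If two of the $U_i$ meet, their union lies in a ball.

We first arrange that no $U_i$ contains a compressing curve. This already holds if $U$ sees neither side. Suppose it sees both. A ball in $int(U)$ can be shrunk into $int(B_1)$ by an isotopy supported in $int(U)$. So there is an isotopy $S_u$, $0\le u\le1$, of $S$ supported in $int(U)$, such that $U_1$ contains a $V$--curve of $S_0$ and a $W$--curve of $S_1$. The set of $u$ for which some $U_i$ contains a $V$--curve is open, and so is the corresponding set for $W$. The two sets are disjoint, by parts 1 and 4 of Lemma~\ref{Lbasic}. So some $u$ lies in neither, and we replace $S$ by $S_u$.

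Perturb the disks so that they are transverse to $S$. By part 2 of Lemma~\ref{Lbasic}, their circles of intersection with $S$ are inessential, and we remove them by surgery. This creates no compressing curve in any $U_i$, since a curve can be pushed off the new disks. Next compress $S$ in each $B_i$ as far as possible. For the same reason, these surgeries are along inessential curves. After deleting spheres, $S$ meets each $B_i$ in disks. So $S\cap U$ is determined by the way in which its arcs in the $3k$ disks pair up $3m$ given points.
\end{proof}

\begin{lemma}\label{Lclosed}
If $U\cong F\times I$, with $F$ closed of genus at least 2, then the empty system of curves has at most three fillings.
\end{lemma}
\begin{proof}
Delete the spheres in $U$. Then $S\cap U$ is empty, or we may assume that it is $H$. If $U$ sees neither side, $H$ is incompressible in $U$ and hence horizontal.

Suppose $U$ sees both sides. Let $B\subset int(U)$ be a ball containing a $V$--curve in its interior. By part 3 of Lemma~\ref{Lbasic}, $H\cap\partial B$ contains an essential curve. An innermost such curve bounds a compressing disk in $U$, and this disk is on the $V$ side because its boundary misses a $V$--curve. Likewise $H$ compresses in $U$ to the $W$ side. Compressing $H$ maximally to both sides in $U$ gives a submanifold $X'\subset U$ in which $H$ is a strongly irreducible Heegaard surface. The boundary of $X'$ is incompressible in $X'$, and by maximality it is incompressible in $U$. So $X'$ is the product between two horizontal surfaces. By \cite{ST1}, $H$ consists of two horizontal surfaces joined by a vertical tube.
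\end{proof}

In the next lemma, the point is that the bound does not depend on the slope of $P$.

\begin{lemma}\label{Lsolid}
Let $U$ be a solid torus whose core is homotopically non-trivial in $M$, and let $P\subset\partial U$ have $m$ components. Then the number of fillings of $P$ is bounded in terms of $m$.
\end{lemma}
\begin{proof}
If some meridian of $U$ misses $P$, apply Lemma~\ref{Lhandle}. So we assume that $P$ has essential components and that they are not meridians. They are then homotopically non-trivial in $M$. If $U$ sees neither side, moves in $U$ make $S\cap U$ incompressible. It then consists of $\partial$--parallel disks and annuli, and the number of possibilities is bounded in terms of $m$.

Suppose $U$ sees both sides. By Lemma~\ref{Lbasic}, the components of $P$ that are trivial in $\partial U$ are inessential in $S$. After surgeries near $\partial U$ they bound disks in a collar of $\partial U$. We remove this collar from $U$ and delete spheres. Now all curves of $S\cap\partial U$ are essential in $S$. Hence a curve in $S\cap U$ that is inessential in $S$ bounds a disk in $S\cap U$.

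The given $V$--curve and $W$--curve lie on one component $Q$ of $S\cap U$. As in Lemma~\ref{Lclosed}, $Q$ has compressing disks in $U$ on both sides, with interiors disjoint from $S$. The other components are incompressible, by parts 1 and 2 of Lemma~\ref{Lbasic}. So they are $\partial$--parallel annuli, and there are boundedly many possibilities for them. We cut along these annuli, keep the solid torus that contains $Q$, and shrink it slightly. Thus we may assume that $S\cap U=Q$. By part 3 of Lemma~\ref{Lbasic}, $\partial Q\ne\emptyset$. The surface $Q$ separates $U$, and $\partial Q$ cuts $\partial U$ into annuli that lie alternately on the $V$ side and the $W$ side.

Let $E$ be a meridian disk whose boundary meets $\partial Q$ minimally. Suppose $Q$ is transverse to $E$. If some circle of $Q\cap E$ is essential, it is a compressing curve. Otherwise an outermost arc $\alpha$ of $Q\cap E$ gives a $\partial$--compressing disk $\Delta$ for $Q$, which meets $\partial U$ in a spanning arc of an annulus $A_\alpha$ of $\partial U-\partial Q$. The frontier of a neighborhood of $\Delta\cup A_\alpha$ on that side of $Q$ contains a disk, whose boundary $\gamma_\alpha$ lies in a small neighborhood of $\alpha\cup\partial A_\alpha$. The curve $\gamma_\alpha$ is essential, since otherwise $Q$ would be an incompressible annulus. So it is a compressing curve. In either case, $Q\cap E$ contains a circle or an arc that gives a $V$--curve or a $W$--curve.

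Take a generic isotopy of $Q$, fixing $\partial Q$, that starts with a $V$--curve in $E$ and ends with a $W$--curve in $E$. At some moment, $Q$ meets two disjoint parallel copies of $E$ so that one gives a $V$--curve and the other gives a $W$--curve. These two curves must intersect. Hence both come from arcs, say $\alpha$ and $\beta$, and the annuli $A_\alpha$ and $A_\beta$ share a boundary circle.

Isotope $Q$ along the two disjoint $\partial$--compressing disks. Then $Q$ meets a collar of $\partial U$ in a surface with two saddles, determined by a spanning arc in $A_\alpha$ and a spanning arc in $A_\beta$. The rest of $Q$ is a surface $Q'$ in a smaller solid torus $U'$. We may assume that $Q'$ misses $\gamma_\alpha$ and $\gamma_\beta$, so it contains no compressing curve.

Case 1. $A_\alpha$ and $A_\beta$ share exactly one boundary circle. The two saddles turn three circles of $\partial Q$ into one circle of the same slope. So $Q'$ is incompressible and consists of $\partial$--parallel annuli. The pair of spanning arcs is unique up to an isotopy of $\partial U$ preserving $\partial Q$. So the number of possibilities for $Q$ is bounded in terms of $m$.

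Case 2. $\partial Q$ has only two components. Then $\partial Q'$ consists of two essential curves of a new slope. They are not meridians: otherwise they would be inessential in $S$, and $Q$ would be an annulus. So $Q'$ is an incompressible annulus, which is parallel into $\partial U'$ through one of its sides, say the $W$ side. The $V$ side of $Q$ consists of a collar of $A_\alpha$, the solid torus on the $V$ side of $Q'$, and a radial 1--handle joining them. Pushing $Q'$ across the parallelism makes this solid torus concentric with $U$, and leaves the 1--handle radial. So $Q$ is an annulus parallel to $A_\alpha$, joined by a radial tube to a torus parallel to $\partial U$. This description does not involve the new slope. There are therefore at most two possibilities in this case.
\end{proof}

\section{Counting surfaces}\label{Scount}

In this section we prove Theorem~\ref{T2}. Let $H\subset M$ be a closed connected surface of genus at most $g$ that is incompressible or strongly irreducible. We use the following consequence of min-max theory, which is the one-parameter case of the area bound in \cite[section 2]{CGK}.

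\begin{theorem}[\cite{CGK}]\label{Tarea}
Let $H_t$, $0\le t\le1$, be a smooth isotopy of a closed surface of genus $k\ge2$ in $M$. There is a smooth family of diffeomorphisms $\psi_t$ isotopic to the identity, with $\psi_0=\psi_1=\mathrm{id}$, such that every $\psi_t(H_t)$ has area at most
$$\max\{\mathrm{area}(H_0),\ \mathrm{area}(H_1),\ 4\pi(k-1)\}+1.$$
\end{theorem}

\begin{lemma}\label{Lposition}
After an isotopy, $H$ is transverse to $\mathcal T$, it meets the 1--skeleton in at most $w$ points, its circles of intersection with 2--simplices are inessential, and one of the following holds.
\begin{enumerate}
\item[(N)] No compressing curve lies in a ball in the $\delta/10$--neighborhood of any one of the following: a simplex; a solid torus $T_2$; the set $O_5[3R,n-3R+1]$ of a block; or the set $O_2[3R,n-3R+1]\cap T_5$ for a block and a persistent tube $T$.
\item[(A)] A $V$--curve and a $W$--curve lie in balls $B_V$ and $B_W$ contained in $int(T_7)$, for some tube $T$.
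\item[(B)] A $V$--curve and a $W$--curve lie in balls $B_V$ and $B_W$ contained in $int(O_0[R+1,n-R])$, for some block.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{FHS} and the Gauss--Bonnet theorem, a closed incompressible surface $F$ can be isotoped to have area at most $2\pi|\chi(F)|+1$. So if $H$ is incompressible, Lemma~\ref{Lweight} gives (N).

Suppose $H$ is strongly irreducible. Call a compressing curve \emph{tiny} if it has diameter less than $\delta$ and meets the open 1--neighborhood of $M_0$. The surface $H$ is isotopic to the frontier in $V$ of a thin neighborhood of the union of $\partial_-V$ and a graph. We may assume that an edge of the graph meets $M_0$. Hence $H$ is isotopic to a surface of area at most $4\pi(g-1)+2$ with a tiny $V$--curve. The same holds for $W$. By Theorem~\ref{Tarea}, there is an isotopy $H_t$ from the first position to the second, through surfaces of area at most $4\pi(g-1)+3$.

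Consider the following \emph{test sets}, where $I=[2R,n-2R+1]$:
\begin{enumerate}
\item[(a)] the open balls of radius $3\delta$ centered within distance 2 of $M_0$;
\item[(b)] the sets $int(T_3)$;
\item[(c)] the sets $int(O_4[I])$, one for each block;
\item[(d)] the sets $int(O_1[I]\cap T_6)$, for each block and each persistent tube $T$.
\end{enumerate}
Say that $t$ has label $V$ if a $V$--curve of $H_t$ lies in a ball in a test set, and define label $W$ similarly. Both conditions are open. By parts 1 and 4 of Lemma~\ref{Lbasic}, $t$ cannot receive both labels from sets of type (a).

Let $t_2$ be the infimum of the times at which there is a tiny $W$--curve. Let $t_1$ be the supremum of the times up to $t_2$ at which there is a tiny $V$--curve. Then $t_1$ has label $V$ and $t_2$ has label $W$, both from sets of type (a). It follows that $t_1<t_2$, and that $H_t$ has no tiny curve for $t\in[t_1,t_2]$. Since this interval is connected, it contains a time $t$ with both labels or with neither.

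Apply Lemma~\ref{Lweight} to $H_t$. Since $H_t$ has no tiny curve, the circles in 2--simplices are inessential, by part 2 of Lemma~\ref{Lbasic}. If $t$ has neither label, then (N) holds.

Suppose $t$ has both labels. The two curves intersect, so the two test sets intersect. If neither set is of type (c), then at least one lies in a solid torus $T_6$, and (A) holds. Suppose one of them is of type (c), for a block $\mathcal B$, and consider the other. If it is of type (b), its tube meets $O_4[I]$ and so is transient for $\mathcal B$. Thus for types (a) and (b), condition (B) holds for $\mathcal B$ by (O2). If it is of type (c) or (d) for a block $\mathcal B'$, then $\mathcal B$ and $\mathcal B'$ share a gap. By Lemma~\ref{Lblocks} and (O3), condition (B) holds for the larger of the two blocks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Put $H$ in the position of Lemma~\ref{Lposition}. Let $(i,j)$ be $(2,5)$ in case (N), $(7,7)$ in case (A), and $(0,0)$ in case (B).

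Call a cell \emph{marked} if it contains a point of intersection of $H$ with the 1--skeleton. We claim that \emph{a union of unmarked cells contains no essential curve of $H$}. Indeed, $H$ meets the 2--simplices of such a union in inessential circles. Deleting the disks that they bound leaves a connected surface that meets every essential curve. By part 3 of Lemma~\ref{Lbasic}, this surface does not lie in a simplex or in a solid torus $T_0$. So it is disjoint from the union.

\emph{Step 1: choosing windows.} In any block, at most $2w'$ zones are met by marked transient cells. So any $R$ consecutive zones contain a run of $12\rho+1$ zones that no marked transient cell meets. For each block we choose two such runs, $[a-6\rho,a+6\rho]$ and $[b-6\rho,b+6\rho]$. In case (N) we take them in $[3R+1,4R]$ and $[n-4R+1,n-3R]$. In cases (A) and (B) we take them in $[1,R]$ and $[n-R+1,n]$. The zones $a-5\rho,\dots,b+5\rho$ form the \emph{range} of the block. The range contains the core.

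Go through the blocks, larger ones first, and \emph{select} a block unless it lies in the range of a block already selected. By Lemma~\ref{Lblocks}, the ranges of the selected blocks have no gap in common. For each selected block take the window determined by $j,a,b$, and in case (N) take its buffers as well.

An \emph{end cell} of a selected block is a transient cell that meets a zone within $5\rho$ of $a$ or $b$, and that is not a simplex in the solid torus $T_i$ of a persistent tube. End cells are unmarked. They cover the boundaries of the windows and buffers, apart from the walls. They also cover the walls that are not long.

\emph{Step 2: in cases (A) and (B), the balls $B_V$ and $B_W$ miss all end cells.} In case (A) the tube $T$ is marked, by the claim. If an end cell of a block met $int(T_7)$, then $T$ would be transient for that block and would meet a zone within $5\rho$ of $a$ or $b$. This contradicts the choice of $a$ and $b$.

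In case (B), let $\mathcal B$ be the given block and put $Z=int(O_0[R+1,n-R])$. Suppose $Z$ meets an end cell of a selected block $\mathcal B'$. The two blocks share a gap, and they are different by the choice of $a$ and $b$. If $\mathcal B'$ lies in a zone of $\mathcal B$, that zone is in the range of $\mathcal B$, and $\mathcal B'$ would not have been selected. If $\mathcal B$ lies in a zone of $\mathcal B'$, that zone is within $6\rho$ of $a$ or $b$. Then $Z$ is covered by unmarked cells, by (O3), contrary to the claim. So $Z$ misses the end cells. Since $\mathcal B$ is selected or lies in the range of a selected block, it also follows that $Z$ lies in a window.

\emph{Step 3: removing circles.} Surger $H$ along its circles of intersection with the 2--simplices, innermost first. In cases (A) and (B) we do this only for the 2--simplices that miss $B_V\cup B_W$. Delete the spheres that now lie inside a simplex or a solid torus $T_0$. The result is an $H$--surface $S$ with at most $w$ points on the 1--skeleton. By Step 2 and part 3 of Lemma~\ref{Lbasic}, $S$ is disjoint from all end cells.

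\emph{Step 4: chambers.} By a \emph{chamber} we mean one of the following:
\begin{enumerate}
\item a component of one of the chosen windows, or one of their buffers;
\item the solid torus $T_i$ of a tube $T$ that meets $S$ and is not contained in a window;
\item a simplex that meets $S$ and is not contained in a chamber of the first two kinds.
\end{enumerate}
The chambers cover $S$.

Let $x$ be a cell that meets $S$, is transient for a selected block, and meets its range. Either $x$ is a simplex in the solid torus $T_i$ of a persistent tube, or $x$ meets only zones strictly between $a+5\rho$ and $b-5\rho$, since it is not an end cell. In the latter case $x$ lies in the window, unless we are in case (N) and $x$ is a simplex between $\partial T_2$ and $\partial T_5$ for a persistent tube. Then, by (O2), $x$ projects radially into a long wall, and so lies in a buffer.

This has two consequences. First, together with (O1) and the disjointness of the ranges, it shows that the chambers have disjoint interiors. Second, by Lemma~\ref{Lblocks}, every cell not in $K$ is transient for a selected block and meets its range. So the tubes and simplices that give chambers of kinds 2 and 3 all belong to $K$.

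Every chamber is neutral. In cases (A) and (B), Step 2 shows that $B_V\cup B_W$ lies in the interior of one chamber. The two curves were not touched in Step 3, so this chamber sees both sides. By part 1 of Lemma~\ref{Lbasic}, every other chamber sees neither. In case (N), suppose that a compressing curve of $S$ lies in a ball in a chamber. Push it off the small disks created in Step 3, by an ambient isotopy that preserves $S$ and moves points less than $\delta/10$. It becomes a compressing curve of $H$ of the sort excluded by (N). So no chamber sees either side.

\emph{Step 5: the count.} There are three cases, boundedly many choices of $a$ and $b$ for each of the boundedly many blocks, and boundedly many subsets of $K$. So there are boundedly many possibilities for the system of chambers, and each system has boundedly many chambers.

The surface $S$ meets the boundaries of the chambers only in the faces of chambers of kind 3, in long walls, and in the walls of buffers. By Step 3, it meets the faces in arcs, with at most $w$ endpoints in all. It meets the walls in at most $w$ circles, since each circle meets the 1--skeleton. These circles lie in the interiors of the walls. Up to an ambient isotopy preserving the chambers, there are therefore boundedly many possibilities for the intersection of $S$ with the boundaries of the chambers.

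Fix one of them. In each chamber $U$, the system of curves $S\cap\partial U$ has boundedly many fillings. This follows from Lemma~\ref{Lhandle} for a simplex, from Lemma~\ref{Lsolid} for a solid torus $T_i$, and from Lemma~\ref{Lclosed} for a product over a closed surface. Any other chamber is a product $Y\times I$ with $\partial Y\ne\emptyset$ and $|\chi(Y)|$ bounded. By Lemma~\ref{Lwindow}, we may choose the product structure so that each curve of $S\cap\partial U$ is trivial in $\partial U$ or is a horizontal circle in $\partial Y\times I$. Take boundedly many arcs that cut $Y$ into a disk. Their products with $I$ cut $U$ into a ball and, after an isotopy, meet the curves in boundedly many points. So Lemma~\ref{Lhandle} applies.

Moves in one chamber leave the other chambers neutral, so we may treat the chambers one at a time. This turns $S$ into one of boundedly many closed surfaces, and $H$ is isotopic to the only component of that surface which is not a sphere.
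\end{proof}

\section{Proof of the main theorem}\label{Sproof}

Theorem~\ref{T2} counts surfaces up to isotopy in $M$. To apply it to generalized splittings, we need to compare this with isotopy in a submanifold.

\begin{lemma}\label{Lrel}
Let $M$ be hyperbolic, and let $X\subset M$ be a compact connected submanifold with incompressible boundary. If two strongly irreducible Heegaard surfaces $H$ and $H'$ of $X$ are isotopic in $M$, then they are isotopic in $X$.
\end{lemma}
\begin{proof}
If $X$ is a product, this follows from \cite{ST1}. So we assume that $X$ is not a product, and that $X\ne M$. Let $\phi$ be a homeomorphism of $M$, isotopic to the identity, with $\phi(H)=H'$. Both $X$ and $\phi(X)$ are obtained by compressing $H'$ maximally to both sides in $M$. By the uniqueness of the characteristic compression body \cite{Bon}, we may assume that $\phi(X)=X$.

Lift $\phi$ to a homeomorphism $\tilde\phi$ of the universal cover that commutes with the deck transformations. Let $\tilde X$ be a component of the preimage of $X$. Then $\tilde X$ and $\tilde\phi(\tilde X)$ have the same stabilizer. If they were different, this stabilizer would fix an edge at $\tilde X$ in the tree dual to the preimage of $\partial X$. Then $\pi_1(X)$ would be carried by a component of $\partial X$, and $X$ would be a product. So $\tilde\phi(\tilde X)=\tilde X$, and $\phi|_X$ is homotopic to the identity. Since it preserves orientation, it is isotopic to the identity by \cite[Theorem 7.1]{W2}.
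\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be closed, orientable, irreducible and atoroidal, with a Heegaard splitting of genus $g$. A reducible splitting of an irreducible manifold is stabilized \cite{W1}, and stabilization is well defined up to isotopy. So it suffices to bound the number of unstabilized splittings of genus at most $g$, and we may assume that $g\ge2$. By geometrization \cite{MT}, either $M$ is hyperbolic, or it is Seifert fibered over $S^2$ with at most three exceptional fibers.

The 3--sphere and the lens spaces have a single unstabilized Heegaard surface \cite{W1,BO}. If there are three exceptional fibers, every irreducible splitting is vertical or horizontal \cite{MS}. A vertical surface is determined by a choice among the exceptional fibers. A horizontal surface is determined by a choice of a fiber, exceptional or regular, and a fibration over the circle of the exterior of that fiber. The exterior has first Betti number one, so this fibration is unique. Hence there is a universal bound in the Seifert case.

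Suppose $M$ is hyperbolic. Each unstabilized splitting of genus at most $g$ is irreducible, and so is the amalgamation of a generalized splitting as in Theorem~\ref{Tthin}. The surface $F$ has boundedly many components, each of genus at most $g$. By Theorem~\ref{T2}, each component lies in one of boundedly many isotopy classes. The isotopy class of a closed incompressible surface is determined by the classes of its components, counted with multiplicity \cite[section 5]{W2}. So there are boundedly many possibilities for $F$.

Fix $F$. Each of the boundedly many surfaces $H_i$ is strongly irreducible in $M$ and has genus at most $g$. By Theorem~\ref{T2} and Lemma~\ref{Lrel}, it lies in one of boundedly many isotopy classes in $X_i$. Finally, there are boundedly many ways to label the sides of the $H_i$ and to order the $X_i$. These data determine the amalgamation, so the number of splittings is bounded in terms of $g$ alone.
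\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} D. Bachman and R. Derby-Talbot, \emph{Non-isotopic Heegaard splittings of Seifert fibered spaces}, Algebr. Geom. Topol. \textbf{6} (2006), 351--372.

\bibitem{BSS} D. Bachman, S. Schleimer and E. Sedgwick, \emph{Sweepouts of amalgamated 3--manifolds}, Algebr. Geom. Topol. \textbf{6} (2006), 171--194.

\bibitem{BS} I. Biringer and J. Souto, \emph{Thick hyperbolic 3--manifolds with bounded rank}, arXiv:1708.01774.

\bibitem{Bon} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 237--270.

\bibitem{BO} F. Bonahon and J.-P. Otal, \emph{Scindements de Heegaard des espaces lenticulaires}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 451--466.

\bibitem{Bow} B. Bowditch, \emph{Bilipschitz triangulations of riemannian manifolds}, preprint, University of Warwick.

\bibitem{BH} S. Brendle and G. Huisken, \emph{Mean curvature flow with surgery of mean convex surfaces in three-manifolds}, J. Eur. Math. Soc. \textbf{20} (2018), 2239--2257.

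\bibitem{Br} W. Breslin, \emph{Thick triangulations of hyperbolic $n$--manifolds}, Pacific J. Math. \textbf{241} (2009), 215--225.

\bibitem{CG} A. Casson and C. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27} (1987), 275--283.

\bibitem{CoG} T. Colding and D. Gabai, \emph{Effective finiteness of irreducible Heegaard splittings of non-Haken 3--manifolds}, Duke Math. J. \textbf{167} (2018), 2793--2832.

\bibitem{CGK} T. Colding, D. Gabai and D. Ketover, \emph{On the classification of Heegaard splittings}, Duke Math. J. \textbf{167} (2018), 2833--2856.

\bibitem{ES} M. Eudave-Mu\~noz and J. Shor, \emph{A universal bound for surfaces in 3--manifolds for a given Heegaard genus}, Algebr. Geom. Topol. \textbf{1} (2001), 31--37.

\bibitem{FHS} M. Freedman, J. Hass and P. Scott, \emph{Least area incompressible surfaces in 3--manifolds}, Invent. Math. \textbf{71} (1983), 609--642.

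\bibitem{HKe} R. Haslhofer and D. Ketover, \emph{Minimal 2--spheres in 3--spheres}, Duke Math. J. \textbf{168} (2019), 1929--1975.

\bibitem{HKl} R. Haslhofer and B. Kleiner, \emph{Mean curvature flow with surgery}, Duke Math. J. \textbf{166} (2017), 1591--1626.

\bibitem{Jo} K. Johannson, \emph{Topology and combinatorics of 3--manifolds}, Lecture Notes in Math. \textbf{1599}, Springer, 1995.

\bibitem{Ke} D. Ketover, \emph{Genus bounds for min-max minimal surfaces}, J. Differential Geom. \textbf{112} (2019), 555--590.

\bibitem{KLS} D. Ketover, Y. Liokumovich and A. Song, \emph{On the existence of minimal Heegaard surfaces}, arXiv:1911.07161.

\bibitem{La} M. Lackenby, \emph{An algorithm to determine the Heegaard genus of simple 3--manifolds}, Algebr. Geom. Topol. \textbf{8} (2008), 911--934.

\bibitem{LT} M. Lackenby and A. Tsvietkova, \emph{Polynomially many surfaces of fixed Euler characteristic in a hyperbolic 3--manifold}, arXiv:2603.03716.

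\bibitem{L1} T. Li, \emph{Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}, Invent. Math. \textbf{167} (2007), 135--177.

\bibitem{L2} T. Li, \emph{Heegaard surfaces and measured laminations, II: non-Haken 3--manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 625--657.

\bibitem{L3} T. Li, \emph{An algorithm to determine the Heegaard genus of a 3--manifold}, Geom. Topol. \textbf{15} (2011), 1029--1106.

\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem{MT} J. Morgan and G. Tian, \emph{The geometrization conjecture}, Clay Math. Monogr. \textbf{5}, Amer. Math. Soc., 2014.

\bibitem{MS} Y. Moriah and J. Schultens, \emph{Irreducible Heegaard splittings of Seifert fibered spaces are either vertical or horizontal}, Topology \textbf{37} (1998), 1089--1112.

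\bibitem{RS} H. Rubinstein and M. Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3--manifolds}, Topology \textbf{35} (1996), 1005--1026.

\bibitem{S} M. Scharlemann, \emph{Local detection of strongly irreducible Heegaard splittings}, Topology Appl. \textbf{90} (1998), 135--147.

\bibitem{ST1} M. Scharlemann and A. Thompson, \emph{Heegaard splittings of $(\text{surface})\times I$ are standard}, Math. Ann. \textbf{295} (1993), 549--564.

\bibitem{ST2} M. Scharlemann and A. Thompson, \emph{Thin position for 3--manifolds}, Contemp. Math. \textbf{164} (1994), 231--238.

\bibitem{Sc} R. Schoen, \emph{Estimates for stable minimal surfaces in three dimensional manifolds}, Ann. of Math. Stud. \textbf{103} (1983), 111--126.

\bibitem{Si} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\bibitem{So} J. Souto, \emph{Geometry, Heegaard splittings and rank of the fundamental group of hyperbolic 3--manifolds}, Geom. Topol. Monogr. \textbf{12} (2007), 351--399.

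\bibitem{W1} F. Waldhausen, \emph{Heegaard-Zerlegungen der 3--Sph\"are}, Topology \textbf{7} (1968), 195--203.

\bibitem{W2} F. Waldhausen, \emph{On irreducible 3--manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

\bibitem{Wh} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. \textbf{139} (2017), 1149--1155.

\end{thebibliography}

\end{document}
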